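# On the Vlasov–Navier–Stokes limit of the Boltzmann system for aerosols

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hydrodynamic limit of the hard-sphere Boltzmann system for heavy particles carried by a light gas, in the scaling of Bernard, Desvillettes, Golse and Ricci. We first prove that renormalized solutions converge, along subsequences and for all times, to weak solutions of the incompressible Vlasov–Navier–Stokes system. No smallness, regularity or compactness of the solutions is assumed. The entropy produced by collisions between the two species replaces the missing bound on the product of their densities. We then use a relative entropy argument to show that the convergence is strong when the data are well prepared and the limit system has a regular solution.

## 1. Introduction

Fog, smoke, fuel sprays and inhaled drugs all consist of heavy particles dispersed in a light gas. Their standard description couples a Vlasov equation for the particles to the Navier–Stokes equations for the gas through a linear drag. Weak solutions of this system were constructed in [6], but its derivation is much less developed. Starting from particles in a continuous fluid, results are available for monokinetic data in Stokes flow [16] and for regularized stochastic models [15]. We follow a second route, proposed in [5], in which both phases are described by Boltzmann equations.

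Let $F(t,x,v)$ and $f(t,x,w)$ be the distribution functions of the particles and of the gas molecules, with $x\in\mathbb T^3$ and $v,w\in\mathbb R^3$. The scaled system is
$$
\begin{aligned}
\partial_tF+v\cdot\nabla F&=\frac1\eta\,\mathcal D(F,f),\\
\partial_tf+\frac1\varepsilon\, w\cdot\nabla f&=\mathcal R(F,f)+\frac1{\varepsilon^2}\,\mathcal C(f).
\end{aligned}\tag{1.1}
$$
Here $\varepsilon$ is the ratio of the particle speed to the molecular speed, and $\eta$ is the ratio of the molecular mass to the particle mass. All collisions are elastic collisions of hard spheres. With $z=w-\varepsilon v$, $\omega\in\mathbb S^2$ and $b=|(w-w_*)\cdot\omega|$,
$$
\mathcal C(f)=\iint(f'f'_*-ff_*)\,b\,d\omega dw_*,
$$
$$
\mathcal D=\iint(F''f''-Ff)|z\cdot\omega|\,d\omega dw,\qquad
\mathcal R=\iint(F''f''-Ff)|z\cdot\omega|\,d\omega dv .
$$
Primes and stars denote evaluation at $w_*$, at $w'=w-((w-w_*)\cdot\omega)\omega$, at $w'_*=w+w_*-w'$, and at
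$$
v''=v+\frac{2\eta}{\varepsilon(1+\eta)}(z\cdot\omega)\omega,\qquad w''=w-\frac{2}{1+\eta}(z\cdot\omega)\omega .
$$
When $\varepsilon\to0$ and $\theta:=\eta/\varepsilon^2\to0$, the expected limit is
$$
\begin{aligned}
&\partial_tF+v\cdot\nabla F+\kappa\nabla_v\cdot[(u-v)F]=0,\\
&\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\kappa\int(v-u)F\,dv,\qquad \nabla\cdot u=0 .
\end{aligned}\tag{1.2}
$$

If $F=0$, then (1.1) is the Boltzmann equation in the diffusive scaling. The program of Bardos, Golse and Levermore [4], which connects its renormalized solutions to Leray solutions, was completed by Golse and Saint-Raymond [13, 14]. For $F\ne0$, the derivation in [5] is formal: uniform bounds and compactness are assumed, and their proof is left open. The closest subsequent work is the preprint of Li and Xiong [17], which is devoted to a rigorous version of the same limit. We have not compared its hypotheses with ours in detail, and we claim no priority for the limit as such. To our knowledge the problem has remained open in the setting of [4], namely for renormalized solutions, large data and all times. We settle it in that setting, in the whole range $\eta=o(\varepsilon^2)$.

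The second species creates three difficulties. Its entropy carries the vanishing weight $\theta$, so the a priori bounds allow $F$ to concentrate. The singular factor $1/\eta$ is compensated by a linear cancellation, whereas only a nonlinear, renormalized equation is available. Finally, the exchange of momentum involves the product $Ff$, which is not known to be integrable.

Our guiding idea comes from Carrillo, Choi and Karper [7]. In their relative entropy estimate for a kinetic-fluid model, a coupling term with an uncontrolled particle density is absorbed by the dissipation of the coupling itself. We use this principle twice. For (1.1), the entropy production between the species gives a meaning to the exchange of momentum and identifies it with the drag. For (1.2), the drag dissipation closes a relative entropy inequality as it does in [7].

Several other ideas are borrowed. The treatment of the gas follows the scheme of [4, 14], including square-root fluctuations, relaxation and conservation defects. Acoustic waves are handled as in [18]. Our renormalization of the particle equation is modeled on the treatment of grazing collisions in [1, 2]. Because of the extra term $\mathcal R$, the compactness results of [14] cannot be quoted, and we prove what we need.

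Section 2 states the results and Section 3 collects the a priori estimates. Section 4 proves convergence to weak solutions, and Section 5 proves strong convergence.

**Notation.** We write $\nabla=\nabla_x$, $Q_T=(0,T)\times\mathbb T^3$, $\varpi=1+|w|$, and $\mathbb P$ for the Leray projector. With $M=(2\pi)^{-3/2}e^{-|w|^2/2}$, set
$$
\langle\phi\rangle=\int\phi M\,dw,\qquad \langle\!\langle\Phi\rangle\!\rangle=\iiint\Phi\, bMM_*\,d\omega dw dw_*,\qquad[\phi]=\phi'+\phi'_*-\phi-\phi_*,
$$
$$
|\phi|_M^2=\langle\phi^2\rangle,\qquad|\Phi|_b^2=\langle\!\langle\Phi^2\rangle\!\rangle,\qquad\|\phi\|_{(k)}^2=\int_{Q_T}\langle\varpi^k\phi^2\rangle\,dxdt .
$$
The linearized operator is $\mathcal L\phi=-\iint[\phi]\,bM_*\,d\omega dw_*$, and $\Pi$ is the orthogonal projection of $L^2(M)$ onto $\operatorname{span}\{1,w,|w|^2\}$. For $\Pi\psi=0$ we write $\hat\psi=\mathcal L^{-1}\psi$ (see Lemma 3.1). With $A=w\otimes w-\frac13|w|^2I$, the constants in (1.2) are
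$$
\nu=\tfrac1{10}\langle A:\hat A\rangle,\qquad\kappa=\tfrac{2\pi}3\langle|w|^3\rangle=\tfrac{8\pi}3\langle|w|\rangle .
$$
Constants $C$ may depend on $T$, on the data and on fixed test functions, but never on $\varepsilon$.

## 2. Main results

### 2.1. Hydrodynamic limit

Let $H(f|g)=\iint(f\log(f/g)-f+g)\,dwdx$. The entropy of (1.1) is
$$
\mathcal E=\varepsilon^{-2}H(f|M)+\iint\Big(\frac{|v|^2}2+\theta\log F\Big)F\,dvdx .
$$
Its two production terms, integrated over $x$ and all collision variables, are
$$
D_1=\frac14\int(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,b,\qquad D_2=\frac12\int(F''f''-Ff)\log\frac{F''f''}{Ff}\,|z\cdot\omega| .
$$

**Definition 2.1.** A nonnegative pair $(F,f)$, weakly continuous in time in $L^1$ and with finite energy and entropy, is a *renormalized solution* of (1.1) if the following hold.

1. The gain and loss parts of $\mathcal D/(1+F)$, $\mathcal R/(1+f)$ and $\mathcal C/(1+f)$ are locally integrable. The functions $\beta(t,F)$ and $\Gamma(f/M)$ satisfy the equations given by the chain rule, in distributions and with their initial values. Here $\beta$ and $\Gamma$ are any $C^1$ functions such that $\beta$, $\partial_t\beta$, $(1+y)\partial_y\beta$, $\Gamma$ and $(1+y)\Gamma'$ are bounded in $y\ge0$, locally uniformly in $t$.
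2. The mass $\iint F\,dvdx$ is constant.
3. $\mathcal E(t)+\int_0^t(\varepsilon^{-4}D_1+\varepsilon^{-2}D_2)\,ds\le\mathcal E(0)$ for a.e. $t$.

These are the solutions of DiPerna and Lions [9, 10]; for their construction in the case of mixtures see [19]. Our theorems concern every pair with these three properties. No local conservation law is assumed.

**Definition 2.2.** A pair $(F,u)$ is a *weak solution of (1.2) with energy $E_0$* if, for every $T$, the function $F\geq0$ is bounded on $Q_T\times\mathbb R^3$, $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, the equations and initial conditions hold in distributions, and for a.e. $t$
$$
\frac12\|u(t)\|_{L^2}^2+\frac12\iint|v|^2F(t)+\int_0^t\Big(\nu\|\nabla u\|_{L^2}^2+\kappa\iint|u-v|^2F\Big)ds\le E_0 .\tag{2.1}
$$

**Theorem 2.1.** *Let $\varepsilon\to0$ and $\eta/\varepsilon^2\to0$. Let $(F_\varepsilon,f_\varepsilon)$ be renormalized solutions of (1.1) with data $(F_0,f^0_\varepsilon)$, where $0\le F_0\in L^\infty$, $(1+|v|^2)F_0\in L^1$, and*
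$$
H_0:=\limsup_{\varepsilon\to0}\varepsilon^{-2}H(f_\varepsilon^0|M)<\infty,\qquad\mathbb P\Big(\frac1\varepsilon\int wf^0_\varepsilon\,dw\Big)\to u_0\ \text{ in distributions.}
$$
*Then along a subsequence, for every $T>0$,*
$$
F_\varepsilon\to F\ \text{ in }L^1(Q_T\times\mathbb R^3),\qquad\frac1\varepsilon\int wf_\varepsilon\,dw\rightharpoonup u\ \text{ in }L^1(Q_T).
$$
*The pair $(F,u)$ is a weak solution of (1.2) with data $(F_0,u_0)$ and energy $E_0=H_0+\frac12\iint|v|^2F_0$.*

If $H_0=\frac12\|u_0\|_{L^2}^2$, we call the data *well prepared*, and (2.1) is then Leray's inequality. An example is $f_\varepsilon^0=M_{\varepsilon u_0}:=M(w-\varepsilon u_0(x))$ for any divergence-free $u_0\in L^2$.

### 2.2. Strong convergence

**Theorem 2.2.** *Assume in addition that the data are well prepared and that $\sqrt{F_0}$ is Lipschitz with compact support. Suppose that (1.2) has a solution $(\bar F,\bar u)$ with these data, where $\bar u\in C^1([0,T]\times\mathbb T^3)$ and $\bar F$ is transported by the characteristics. Then the whole family satisfies*
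$$
\int_0^T\Big(\varepsilon^{-2}H(f_\varepsilon|M_{\varepsilon\bar u})+\iint(1+|v|^2)|F_\varepsilon-\bar F|\,dvdx\Big)dt\to0 .
$$

**Remark 2.1.** Every nonnegative $F_0\in C^2_c$ has a Lipschitz square root. For the existence of regular solutions see [3, Chapter 4]. We do not treat the inelastic collision model also considered in [5], nor do we identify the equation for the temperature fluctuation.

## 3. Preliminary material

### 3.1. A priori entropy estimates

We assume $\varepsilon,\theta\le1/4$ and often omit the index $\varepsilon$ on gas quantities. Define
$$
G=\frac{f_\varepsilon}M,\quad s=\sqrt G-1,\quad\gamma=\frac{2s}\varepsilon,\quad\tau=\min(|s|,1),\quad h=\langle G\log G-G+1\rangle,
$$
$$
q_\varepsilon=\frac{\sqrt{G'G'_*}-\sqrt{GG_*}}{\varepsilon^2},\qquad r_\varepsilon=\frac{|z\cdot\omega|^{1/2}}\varepsilon\Big(\sqrt{F_\varepsilon''f_\varepsilon''}-\sqrt{F_\varepsilon f_\varepsilon}\Big).
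$$
For fixed $\omega$, the map $(v,w)\mapsto(v'',w'')$ is a linear involution, so it preserves Lebesgue measure. It reverses $z\cdot\omega$ and preserves both $|z|$ and
$$
v_c=v+\frac{\eta z}{\varepsilon(1+\eta)},\qquad |v_c-v|\le\theta\varepsilon|z| .
$$

**Proposition 3.1.** *We have $|s|_M^2\le h$ and*
$$
\operatorname*{ess\,sup}_t\Big(\varepsilon^{-2}\int h\,dx+\iint|v|^2F_\varepsilon\Big)\le C,
$$
$$
\int|q_\varepsilon|_b^2\,dx\le\varepsilon^{-4}D_1,\qquad 2\int r_\varepsilon^2\,d\omega dwdvdx\le\varepsilon^{-2}D_2 .\tag{3.1}
$$
*The right-hand sides of (3.1) are bounded in $L^1(0,\infty)$.*

*Proof.* Since $F\log F\ge-|v|^2F-e^{-|v|^2}$,
$$
\theta\iint F_\varepsilon\log F_\varepsilon\ge-\theta\iint|v|^2F_\varepsilon-C\theta .\tag{3.2}
$$
Combine this with the entropy inequality and the elementary bounds $y\log y-y+1\ge(\sqrt y-1)^2$ and $(y-y')\log(y/y')\ge4(\sqrt y-\sqrt{y'})^2$. ∎

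In these variables the renormalized gas equation is
$$
(\varepsilon\partial_t+w\cdot\nabla)\frac{\Gamma(G)}\varepsilon=S^1+S^2,\tag{3.3}
$$
$$
S^1=\Gamma'(G)\iint\big(2q_\varepsilon\sqrt{GG_*}+\varepsilon^2q_\varepsilon^2\big)bM_*\,d\omega dw_*,
$$
$$
S^2=\frac{\Gamma'(G)}M\iint\big(2\varepsilon r_\varepsilon\sqrt{F_\varepsilon f_\varepsilon|z\cdot\omega|}+\varepsilon^2r_\varepsilon^2\big)\,d\omega dv .
$$
We use two choices of $\Gamma$. The first is $\Gamma_0(G)=(G-1)^2/(G+1)^2$. The second, $\Gamma_1$, is smooth, equal to $G-1$ for $G\le2$, and constant for $G\ge3$. In both cases $|\Gamma(G)|\le C\tau$ and $|\Gamma'(G)|\sqrt G\le C$. We set $g_\varepsilon=\Gamma_1(G)/\varepsilon$ and note that
$$
|g_\varepsilon-\gamma|\le C\tau|\gamma| .\tag{3.4}
$$

### 3.2. Relaxation and velocity averaging

The first lemma is Hilbert's theorem; see [8, Chapter 7].

**Lemma 3.1.** *If $\psi\in L^2(M)$ and $\Pi\psi=0$, there is a unique $\hat\psi$ with $\mathcal L\hat\psi=\psi$ and $\Pi\hat\psi=0$. It satisfies $|\varpi\hat\psi|_M\le C|\psi|_M$.*

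The next lemma is pointwise in $(t,x)$ and is proved in Appendix A.

**Lemma 3.2.** *Let $\Pi\psi=0$, $L\ge0$, $\Lambda\ge2$ and $k\ge2$. Then*
$$
\varepsilon^{-1}\langle\psi\gamma\rangle=\tfrac12\langle\!\langle q_\varepsilon[\hat\psi]\rangle\!\rangle+\tfrac14\langle\!\langle\gamma\gamma_*[\hat\psi]\rangle\!\rangle,\qquad|\langle\!\langle\phi\tilde\phi_*[\hat\psi]\rangle\!\rangle|\le C|\psi|_M|\phi|_M|\tilde\phi|_M,\tag{3.5}
$$
$$
|\gamma-\Pi\gamma|_M\le C\big(|s|_M|\gamma|_M+\varepsilon|q_\varepsilon|_b\big),\tag{3.6}
$$
$$
\langle|w|^2s^2\mathbf 1_{|w|>L}\rangle\le C(h+e^{-L^2/8}),\qquad\langle s^2\mathbf 1_{s>\Lambda}\rangle\le h/\log\Lambda,\tag{3.7}
$$
$$
\langle|w|^2s^2\rangle+\langle|w|^k\tau^2\rangle\le C_k\big(h+\varepsilon^3+\varepsilon^4|\log\varepsilon|^k|q_\varepsilon|_b^2\big).\tag{3.8}
$$

By (3.8) and Proposition 3.1,
$$
\|\gamma\|_{(2)}\le C,\qquad\|\tau/\varepsilon\|_{(k)}\le C_k\quad\text{for every }k.\tag{3.9}
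$$

We also need three standard facts about transport equations.

**Lemma 3.3.**

*(a) [20] Let $B_n$ be bounded in $L^\infty$. Suppose that $(\partial_t+v\cdot\nabla)B_n$ is a sum of $v$-derivatives, of order at most two, of measures that are locally bounded uniformly in $n$. Then $\int B_n\phi\,dv$ is relatively compact in $L^1_{loc}$ for every $\phi\in C_c^\infty$.*

*(b) [12] The operator $\mathcal T=(1+\varepsilon\partial_t+w\cdot\nabla)^{-1}$ is a contraction on $L^1(\mathbb R\times\mathbb T^3\times\mathbb R^3)$. For bounded, compactly supported $\psi(w)$,*
$$
\Big\|\int\psi\,\mathcal TS\,dw\Big\|_{L^2_tH^{1/2}_x}\le C_\psi\|S\|_{L^2}
$$
*uniformly in $\varepsilon$.*

*(c) [11] If $u\in L^2(0,T;H^1)$ and $F$ is a bounded distributional solution of the first equation of (1.2), then the chain rule holds for $\beta(t,F)$, with its initial value, for every $\beta\in C^1$.*

## 4. Convergence to weak solutions (Theorem 2.1)

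We extract a subsequence such that, for every $T$, $\gamma\rightharpoonup g$, $q_\varepsilon\rightharpoonup q$ and $r_\varepsilon\rightharpoonup r$ in their respective $L^2$ spaces. Further subsequences are taken without comment. By (3.6), $|\gamma-\Pi\gamma|_M\to0$ in $L^1(Q_T)$. Therefore
$$
g=\varrho+u\cdot w+\vartheta\,\frac{|w|^2-3}2,\qquad\varrho,u,\vartheta\in L^\infty(0,T;L^2).
$$
Set $u_\varepsilon=\langle w\gamma\rangle$. Since $G=1+\varepsilon\gamma+\varepsilon^2\gamma^2/4$, (3.9) gives $\varepsilon^{-1}\int wf_\varepsilon\,dw-u_\varepsilon\to0$ in $L^1(Q_T)$, and $u_\varepsilon\rightharpoonup u$.

### 4.1. The viscous stress

**Lemma 4.1.** *We have $\nabla\cdot u=0$ and*
$$
\tfrac12\langle\!\langle q[\hat A]\rangle\!\rangle=-\nu(\nabla u+\nabla u^T),\qquad\int|q|_b^2\,dx\ge\nu\|\nabla u\|_{L^2}^2 .
$$

*Proof.* Take $\Gamma=\Gamma_1$ in (3.3). By (3.4), $g_\varepsilon\to g$ in distributions. By (3.9), $\Gamma_1'(G)\sqrt{GG_*}\to1$ strongly in $L^2(bMM_*\,dxdt)$. The Cauchy–Schwarz inequality and Proposition 3.1 give $S^2=O(\varepsilon)$ in $L^1_{loc}$. Hence
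$$
w\cdot\nabla g=2\iint q\,bM_*\,d\omega dw_* .
$$
By density, this identity can be tested against $\phi M$ for any $\phi\in L^2(\varpi M)$. The symmetries of $q$ give $\langle\!\langle q\phi\rangle\!\rangle=-\frac14\langle\!\langle q[\phi]\rangle\!\rangle$. The choice $\phi=1$ yields $\nabla\cdot u=0$. By isotropy,
$$
\langle\hat A_{ij}A_{kl}\rangle=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big).
$$
As $\hat A$ is even, the choice $\phi=\hat A$ yields the stated identity. In particular $u\in L^2(0,T;H^1)$.

Let $E=\nabla u+\nabla u^T$. Then $|[\hat A]:E|_b^2=8\nu|E|^2$, and so
$$
\nu|E|^2=-\tfrac12\langle\!\langle q[\hat A]\rangle\!\rangle:E\le|q|_b\sqrt{2\nu}\,|E| .
$$
It remains to use $\frac12\|E\|_{L^2}^2=\|\nabla u\|_{L^2}^2$. ∎

### 4.2. The Vlasov equation

We first compute the mean force on a particle. Let $\chi$ be radial and smooth with $0\le\chi\le1$, either compactly supported or identically one. Put $\kappa_\chi=\frac{2\pi}3\langle\chi|w|^3\rangle$. Insert $G=1+\varepsilon\gamma+\varepsilon^2\gamma^2/4$ and expand $M(z+\varepsilon v)$ in the first term. For bounded $v$ this gives
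$$
\frac{2\pi}\varepsilon\int\chi(z)|z|z\,f_\varepsilon\,dw=2\pi\langle\chi|w|w\gamma\rangle-\kappa_\chi v+O(\varepsilon)\big(1+\langle\varpi^2\gamma^2\rangle\big).\tag{4.1}
$$
The weight $\varpi^2$ can be omitted if $\chi$ has compact support. Moreover $2\pi\langle\chi|w|w\gamma\rangle\rightharpoonup\kappa_\chi u$ in $L^2(Q_T)$. We will also use
$$
\int|z\cdot\omega|\,d\omega=2\pi|z|,\qquad\int|z\cdot\omega|(z\cdot\omega)\omega\,d\omega=\pi|z|z .
$$

**Lemma 4.2.** *$F_\varepsilon$ converges in $L^1(Q_T\times\mathbb R^3)$ to a bounded solution $F$ of the first equation of (1.2) with datum $F_0$.*

*Proof.* Let $\ell\in C^1([0,\infty))$ be concave and bounded, with $0\le\ell(y)\le y$. Define
$$
K(t)=(1+\|F_0\|_{L^\infty})e^{3\kappa t},\qquad\beta(t,y)=K\ell(y/K),\qquad B_\varepsilon=\beta(t,F_\varepsilon),\qquad B^0=\beta(0,F_0).
$$
The function $N=B_\varepsilon-F_\varepsilon\partial_y\beta$ satisfies $0\le N\le C$ and $\partial_t\beta=3\kappa N$.

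1\. *A linear inequality.* Concavity gives $F''_\varepsilon\,\partial_y\beta(t,F_\varepsilon)\ge B_\varepsilon''-N$. Consequently
$$
\partial_y\beta\;\mathcal D(F_\varepsilon,f_\varepsilon)\ge\mathcal D(B_\varepsilon,f_\varepsilon)-N\,\mathcal D(1,f_\varepsilon).
$$
For fixed $v$ and $\omega$, the map $w\mapsto w''$ multiplies $(w-\varepsilon v)\cdot\omega$ by $-(1-\eta)/(1+\eta)$ and fixes the other components. Changing variables in the gain term, we find
$$
\lambda_\varepsilon:=\frac1\eta\mathcal D(1,f_\varepsilon)=\frac{8\pi}{(1-\eta)^2}\int|z|f_\varepsilon\,dw\longrightarrow8\pi\langle|w|\rangle=3\kappa\quad\text{in }L^1_{loc}.
$$
The renormalized equation thus implies
$$
(\partial_t+v\cdot\nabla)B_\varepsilon\ge\frac1\eta\mathcal D(B_\varepsilon,f_\varepsilon)+N(3\kappa-\lambda_\varepsilon),\tag{4.2}
$$
and the last term tends to zero in $L^1_{loc}$.

2\. *Passage to the limit.* For a test function $\phi$,
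$$
\frac1\eta\int\mathcal D(B_\varepsilon,f_\varepsilon)\phi\,dv=\frac1\eta\iiint B_\varepsilon f_\varepsilon\,(\phi''-\phi)\,|z\cdot\omega|\,d\omega dwdv .
$$
For fixed $(w,\omega)$, the set of $v$ such that $v$ or $v''$ lies in the support of $\phi$ has bounded measure, and $|z|\le C\varpi$ on this set. The remainder in the first-order Taylor expansion of $\phi''-\phi$ is at most $C\min(|v''-v|^2,|v''-v|)$. Since $G\le2+2s^2$, its contribution is at most
$$
C\int f_\varepsilon\min(\theta\varpi^3,\varepsilon^{-1}\varpi^2)\,dw\le C\theta+C\varepsilon\langle\varpi^2\gamma^2\rangle,
$$
which tends to zero in $L^1(Q_T)$. The linear term is $\int B_\varepsilon\,a_\varepsilon\cdot\nabla_v\phi\,dv$, where $(1+\eta)a_\varepsilon$ is the expression (4.1) with $\chi\equiv1$.

These bounds involve only $\phi$ and two of its $v$-derivatives in the supremum norm. The nonnegative difference of the two sides of (4.2) is therefore locally bounded in $L^1$, and Lemma 3.3(a) applies. If $B$ is the weak limit of $B_\varepsilon$, then $\int B_\varepsilon\nabla_v\phi\,dv$ converges strongly in $L^2(Q_T)$. We obtain
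$$
\partial_tB+v\cdot\nabla B+\kappa\nabla_v\cdot[(u-v)B]=\mu\ge0
$$
with initial value $B^0$, where $\mu$ is a measure on $[0,\infty)\times\mathbb T^3\times\mathbb R^3$.

Test this equation with $(T-t)_+$ times a cutoff in $v$ at radius $L$. The function $y_L=\int_{L\le|v|\le2L}B\,dv$ satisfies $y_L\le CL^3$ and $\int y_L\,dx\le CL^{-2}$. Hence $L^{-1}\int(|u|+L)y_L\,dx\to0$ as $L\to\infty$, and
$$
\int_0^T\!\!\iint B-T\iint B^0=\int(T-t)_+\,d\mu\ge0 .\tag{4.3}
$$

3\. *No concentration.* Choose $\ell(y)=y$ on $[0,1]$, so that $B^0=F_0$. We have $B_\varepsilon\le F_\varepsilon$, the mass of $F_\varepsilon$ is that of $F_0$, and the energy bound gives tightness in $v$. By (4.3), $F_\varepsilon-B_\varepsilon\to0$ in $L^1$ and $\mu=0$. Thus $F_\varepsilon$ converges weakly in $L^1$ to the bounded solution $F:=B$.

4\. *No oscillation.* Now choose $\ell(y)=y/(1+y)$. By Lemma 3.3(c), $\beta(t,F)$ solves the Vlasov equation, and the cutoff argument above shows that its mass is that of $B^0$. By (4.3) and weak convergence, the integral of
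$$
\beta(t,F)+\partial_y\beta(t,F)(F_\varepsilon-F)-\beta(t,F_\varepsilon)=\frac{(F_\varepsilon-F)^2}{K(1+F/K)^2(1+F_\varepsilon/K)}
$$
tends to zero. Hence $F_\varepsilon\to F$ in measure, and therefore in $L^1$. ∎

### 4.3. The drag force

The bound on $r_\varepsilon$ now allows us to identify the exchange of momentum without any global control of $F_\varepsilon f_\varepsilon$.

**Lemma 4.3.** *For a.e. $(t,x,v)$,*
$$
2\iint r\sqrt{FM|w\cdot\omega|}\;w\,d\omega dw=\kappa(v-u)F,\qquad2\iint r^2\,d\omega dw\ge\kappa|u-v|^2F .
$$

*Proof.* Choose $\Lambda_\varepsilon\to\infty$ so slowly that $\varepsilon\Lambda_\varepsilon^2\to0$ and $\Lambda_\varepsilon\|F_\varepsilon-F\|_{L^1}\to0$. Let $\Omega_\varepsilon\subset Q_T$ be the set where $|\gamma|_M\le\Lambda_\varepsilon$. Its complement has vanishing measure. For a vector test function $\phi$ and a compactly supported $\chi$, set
$$
\Psi=\mathbf 1_{\Omega_\varepsilon}\,\chi(z)\,(z\cdot\omega)\;\omega\cdot\phi(t,x,v_c).
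$$
This function changes sign under the collision map, and $\int f_\varepsilon\,dw\le C$ on $\Omega_\varepsilon$. Integrating $\varepsilon^{-1}(F_\varepsilon''f_\varepsilon''-F_\varepsilon f_\varepsilon)|z\cdot\omega|\Psi$ over all variables therefore gives
$$
\int\big(2r_\varepsilon\sqrt{F_\varepsilon f_\varepsilon|z\cdot\omega|}+\varepsilon r_\varepsilon^2\big)\Psi=-\frac2\varepsilon\int F_\varepsilon f_\varepsilon|z\cdot\omega|\,\Psi .
$$

On $\Omega_\varepsilon$ we have $\|\sqrt{f_\varepsilon}-\sqrt M\|_{L^2_w}\le\varepsilon\Lambda_\varepsilon$. Hence $\mathbf 1_{\Omega_\varepsilon}\sqrt{F_\varepsilon f_\varepsilon}\to\sqrt{FM}$ in $L^2$, and the left side passes to the limit.

On the right side, replacing $v_c$ by $v$ costs $O(\theta)$. We then use (4.1), whose error is $O(\varepsilon\Lambda_\varepsilon^2)$ on $\Omega_\varepsilon$, and replace $F_\varepsilon$ by $F$ at the cost $O(\Lambda_\varepsilon\|F_\varepsilon-F\|_{L^1})$. The limit is $\kappa_\chi\int F(v-u)\cdot\phi$. Letting $\chi\to1$, we obtain
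$$
2\iint r\sqrt{FM|w\cdot\omega|}\,(w\cdot\omega)\omega\,d\omega dw=\kappa(v-u)F .\tag{4.4}
$$

The function $r_\varepsilon$ is odd under the collision map, so $r$ is odd under the reflection $w\mapsto w-2(w\cdot\omega)\omega$. We may therefore replace $(w\cdot\omega)\omega$ by $w$ in (4.4). The inequality follows from (4.4) and Cauchy–Schwarz, because $\iint M|w\cdot\omega|^3(\omega\cdot e)^2\,d\omega dw=\kappa/2$ for every unit vector $e$. ∎

### 4.4. Compactness of the gas fluctuations

Let $j_a$ be a mollifier in $x$ at scale $a$. We call a family $m_\varepsilon$, bounded in $L^\infty(0,T;L^2)$, *$x$-compact* if
$$
\lim_{a\to0}\limsup_{\varepsilon\to0}\|m_\varepsilon-j_a*m_\varepsilon\|_{L^2(Q_T)}=0 .
$$
Since $j_a*m_\varepsilon$ is uniformly bounded for fixed $a$, such a family tends to zero in $L^2$ on any sequence of sets of vanishing measure.

**Lemma 4.4.** *The family $u_\varepsilon$ is $x$-compact. Set $\tilde\gamma=\gamma\mathbf 1_{G\le2}$. For every $k$,*
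$$
\|\gamma-\Pi\gamma\|_{(0)}+\|\gamma\mathbf 1_{G>2}\|_{(1)}+\|\varepsilon^{-1}\mathbf 1_{G>2}\|_{(k)}+\|\tilde\gamma-\Pi\gamma\|_{(k)}\to0,
$$
*and $|\varepsilon^{-1}\varpi^k\tau\tau_*|_b\to0$ in $L^2(Q_T)$.*

*Proof.* 1\. Let $\Gamma\in\{\Gamma_0,\Gamma_1\}$, and let $\psi$ be bounded and supported in $|w|\le L$. We claim that $m=\varepsilon^{-1}\langle\psi\Gamma(G)\rangle$ is $x$-compact.

Put $n=\int(1+\varepsilon|v|)F_\varepsilon\,dv$, which converges in $L^1(Q_T)$ by Lemma 4.2. For $|w|\le L$, the right side of (3.3) is bounded by a constant times
$$
\iint\big(|q_\varepsilon|(1+|s_*|)+\varepsilon^2q_\varepsilon^2\big)bM_*\,d\omega dw_*+\varepsilon\sqrt n\,\|r_\varepsilon\|_{L^2_{v,\omega}}+\varepsilon^2\|r_\varepsilon\|_{L^2_{v,\omega}}^2 .
$$
Fix $\Lambda\ge2$. The contributions of $s_*\le\Lambda$ and of $n\le\varepsilon^{-2}$ are $O(\Lambda)$ in $L^2$. By (3.7), (3.9) and interpolation,
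$$
\|s\mathbf 1_{s>\Lambda}\|_{(1)}\le C\varepsilon(\log\Lambda)^{-1/4}.
$$
Also $\int n\mathbf 1_{n>\varepsilon^{-2}}\to0$. The remaining contributions, including the quadratic terms, thus have $L^1$ norm at most $C\varepsilon(\log\Lambda)^{-1/4}+o(\varepsilon)$.

Multiply by a cutoff $\zeta\in C_c^\infty(0,T)$ and apply Lemma 3.3(b). This gives $\zeta m=m_1+m_2$ with
$$
\|m_1\|_{L^2_tH^{1/2}_x}\le C\Lambda,\qquad\|m_2\|_{L^1}\le C\varepsilon(\log\Lambda)^{-1/4}+o(\varepsilon).
$$
Write $Y=\zeta(m-j_a*m)=Y_1+Y_2$ accordingly. Since $|Y|\le C/\varepsilon$,
$$
\|Y\|_{L^2}^2\le\|Y_1\|_{L^2}^2+2\|Y\|_{L^\infty}\|Y_2\|_{L^1}\le C\Lambda^2a+C(\log\Lambda)^{-1/4}+o(1).
$$
Let $\varepsilon\to0$, then $a\to0$, then $\Lambda\to\infty$. The bound in $L^\infty(0,T;L^2)$ allows us to remove $\zeta$, and the claim follows.

2\. We next prove
$$
\int_{Q_T}|\gamma|_M^2\min(|s|_M,1)\,dxdt\to0 .\tag{4.5}
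$$
For $\alpha>0$, the set $Z=\{|s|_M>\alpha\}$ has measure at most $C\varepsilon^2/\alpha^2$. Its complement contributes at most $C\alpha$ to (4.5). Where $s\le\Lambda$ we have $s^2\le C_\Lambda\Gamma_0(G)$. With $m=\varepsilon^{-1}\langle\mathbf 1_{|w|\le L}\Gamma_0(G)\rangle$, (3.7) and (3.9) give
$$
\int_Z|\gamma|_M^2\le\frac C{\log\Lambda}+\frac C{L^2}+\frac{C_\Lambda}\varepsilon|Z|^{1/2}\|m\|_{L^2(Z)} .
$$
The last term tends to zero by Step 1. Letting $\Lambda,L\to\infty$ and $\alpha\to0$ proves (4.5).

3\. By (3.6) and (4.5), $\|\gamma-\Pi\gamma\|_{(0)}\to0$. By (3.4) and (4.5), $\langle|g_\varepsilon-\gamma|\rangle\to0$ in $L^2(Q_T)$. Step 1 therefore shows that $\langle\psi\gamma\rangle$ is $x$-compact for bounded, compactly supported $\psi$. By density the same holds for $\psi=w$.

Next, Cauchy–Schwarz and Chebyshev's inequality give
$$
|\mathbf 1_{G>2}\Pi\gamma|_M^2\le C|\gamma|_M^2\langle\varpi^4\mathbf 1_{G>2}\rangle\le C|\gamma|_M^2\min(|s|_M,1).
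$$
Hence $\|\gamma\mathbf 1_{G>2}\|_{(0)}\to0$. The same follows for $\varepsilon^{-1}\mathbf 1_{G>2}$ and for $\tilde\gamma-\Pi\gamma$. By (4.5), also $\int_{Q_T}\varepsilon^{-2}\langle\tau^2\rangle^2\to0$.

All weights are recovered by interpolation with (3.9), using $\mathbf 1_{G>2}\le C\tau$, $|\tilde\gamma|\le2\tau/\varepsilon$, $\tau_*\le1$ and $b\le\varpi\varpi_*$. ∎

### 4.5. The Navier–Stokes equations

From now on $\Gamma=\Gamma_1$. For a polynomial $\xi(w)$, write $\xi^\flat=\xi\mathbf 1_{|w|\le\varepsilon^{-1/4}}$. In any Gaussian $L^2$ norm with polynomial weight, $\xi-\xi^\flat$ is smaller than every power of $\varepsilon$.

**Lemma 4.5.** *Let $\xi$ be $w_i$ or $|w|^2$.*

*(i) $\varepsilon^{-1}\langle\xi^\flat S^1\rangle\to0$ in $L^1(Q_T)$.*

*(ii) $\varepsilon^{-1}\langle\xi^\flat S^2\rangle$ is bounded in $L^1(Q_T)$, and $\varepsilon^{-1}\langle w^\flat S^2\rangle\rightharpoonup\kappa\int(v-u)F\,dv$.*

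*(iii) The stress $\Sigma_\varepsilon:=\varepsilon^{-1}\langle A^\flat g_\varepsilon\rangle$ satisfies*
$$
\Sigma_\varepsilon=u_\varepsilon\otimes u_\varepsilon-\tfrac13|u_\varepsilon|^2I+\tfrac12\langle\!\langle q_\varepsilon[\hat A]\rangle\!\rangle+o(1)\quad\text{in }L^1(Q_T).
$$

*Proof.* In (i) and (ii), the terms containing $q_\varepsilon^2$ and $r_\varepsilon^2$ are $O(\varepsilon^{1/2})$, because $|\xi^\flat|\le\varepsilon^{-1/2}$.

(i) Put $\tilde s=s\mathbf 1_{G\le2}$. Then
$$
\Gamma_1'(G)\sqrt{GG_*}=1+\tilde s+\tilde s_*+O\big(\mathbf 1_{G>2}+|s_*|\mathbf 1_{G_*>2}+\tau\tau_*\big).
$$
By Lemma 4.4, the error multiplied by $\xi/\varepsilon$ tends to zero in $L^2(bMM_*\,dxdt)$. Its pairing with $q_\varepsilon$ is thus negligible. The other terms are bounded, so in them we may replace $\xi^\flat$ by $\xi$. Since $\xi$ is a collision invariant, $\langle\!\langle\xi q_\varepsilon\rangle\!\rangle=0$ and
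$$
\frac2\varepsilon\langle\!\langle\xi q_\varepsilon(\tilde s+\tilde s_*)\rangle\!\rangle=-\frac14\langle\!\langle(\xi+\xi_*)\,q_\varepsilon\,[\tilde\gamma-\Pi\gamma]\rangle\!\rangle .
$$
This tends to zero in $L^1(Q_T)$ by Lemma 4.4.

(ii) The main term is
$$
2\iiint r_\varepsilon\,\xi^\flat\,\Gamma_1'(G)\sqrt G\,\sqrt{F_\varepsilon M|z\cdot\omega|}\,d\omega dwdv .
$$
The factor $\Gamma_1'(G)\sqrt G$ is bounded and tends to one in measure on bounded sets of $w$. Moreover,
$$
\big|F_\varepsilon|z\cdot\omega|-F|w\cdot\omega|\big|\le|w||F_\varepsilon-F|+\varepsilon|v|F_\varepsilon .
$$
The coefficient of $r_\varepsilon$ therefore converges strongly in $L^2$ to $\xi\sqrt{FM|w\cdot\omega|}$. We conclude by Lemma 4.3.

(iii) We may replace $A^\flat$ by $A$. We have $\Gamma_1(G)=2s+\tilde s^2+O(|s|\mathbf 1_{G>2})$, and the last term contributes at most $C\|\varepsilon^{-1}\mathbf 1_{G>2}\|_{(4)}\|\gamma\|_{(0)}\to0$. By (3.5),
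$$
\Sigma_\varepsilon=\tfrac12\langle\!\langle q_\varepsilon[\hat A]\rangle\!\rangle+\tfrac14\langle\!\langle\gamma\gamma_*[\hat A]\rangle\!\rangle+\tfrac14\langle A\tilde\gamma^2\rangle+o(1).
$$
Lemma 4.4 and the bilinear bound in (3.5) allow us to replace $\gamma$ and $\tilde\gamma$ by $\phi=\Pi\gamma$. As $(\phi+\phi_*)^2$ is unchanged by collisions, $\phi'\phi'_*-\phi\phi_*=-\frac12[\phi^2]$. Hence
$$
\langle\!\langle\phi\phi_*[\hat A]\rangle\!\rangle=\tfrac14\langle\!\langle[\phi^2][\hat A]\rangle\!\rangle=\langle A\phi^2\rangle .
$$
The quadratic terms add up to $\frac12\langle A\phi^2\rangle=u_\varepsilon\otimes u_\varepsilon-\frac13|u_\varepsilon|^2I$. ∎

Define $U_\varepsilon=\langle w^\flat g_\varepsilon\rangle$ and $P_\varepsilon=\frac13\langle(|w|^2)^\flat g_\varepsilon\rangle$, which are bounded in $L^\infty(0,T;L^2)$. By (3.4), (3.9) and Lemma 4.4,
$$
U_\varepsilon-u_\varepsilon\to0,\qquad\tfrac13\langle(|w|^2w)^\flat g_\varepsilon\rangle-\tfrac53U_\varepsilon\to0\quad\text{in }L^1(Q_T).
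$$
Taking moments of (3.3) and using Lemma 4.5, we obtain
$$
\partial_tU_\varepsilon+\frac1\varepsilon\nabla P_\varepsilon+\nabla\cdot\Sigma_\varepsilon=\frac1\varepsilon\langle w^\flat(S^1+S^2)\rangle,\tag{4.6}
$$
$$
\varepsilon\partial_tP_\varepsilon+\tfrac53\nabla\cdot U_\varepsilon\to0\quad\text{in }L^1(0,T;W^{-1,1}).\tag{4.7}
$$

**Lemma 4.6.** *For every smooth divergence-free $\varphi$,*
$$
\int_{Q_T}u_\varepsilon\otimes u_\varepsilon:\nabla\varphi\to\int_{Q_T}u\otimes u:\nabla\varphi .
$$

*Proof.* Since $u_\varepsilon$ is bounded in $L^\infty(0,T;L^2)$, we may assume that $\varphi$ has compact support in $(0,T)$. By $x$-compactness, it suffices to prove the statement with $j_a*U_\varepsilon$ and $j_a*u$ in place of $u_\varepsilon$ and $u$, for fixed $a$.

Write $j_a*U_\varepsilon=V+\nabla\pi$ with $V=\mathbb P(j_a*U_\varepsilon)$, and put $P=j_a*P_\varepsilon$. These functions are bounded in $L^\infty(0,T;C^k)$ for every $k$. By (4.6), $\partial_tV$ is bounded in $L^1(0,T;C^k)$. Hence $V\to j_a*u$ strongly in $L^2$, while $\nabla\pi\rightharpoonup0$.

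Only $\nabla\pi\otimes\nabla\pi$ remains to be treated. By (4.6) and (4.7), both $\varepsilon\partial_t\nabla\pi+\nabla P$ and $\varepsilon\partial_tP+\frac53\Delta\pi$ tend to zero in $L^1(0,T;C^k)$. Therefore
$$
\nabla\cdot(\nabla\pi\otimes\nabla\pi)=\nabla\Big(\tfrac12|\nabla\pi|^2-\tfrac3{10}P^2\Big)-\tfrac35\varepsilon\,\partial_t(P\nabla\pi)+o(1),
$$
and this vanishes in the limit when tested against $\varphi$. ∎

### 4.6. Proof of Theorem 2.1

The Vlasov equation was obtained in Lemma 4.2. Test (4.6) with a divergence-free field. Lemmas 4.1, 4.5 and 4.6 give the Navier–Stokes equations in (1.2).

For the initial value, note that $|\Gamma_1(G)-(G-1)|\le Cs^2$. Applying (3.7) at $t=0$ with $L=\varepsilon^{-1/4}$ shows that
$$
U_\varepsilon(0)-\varepsilon^{-1}\int wf^0_\varepsilon\,dw\to0\quad\text{in }L^1(\mathbb T^3).
$$
The initial velocity is therefore $u_0$.

It remains to prove (2.1). Let $e_g$ and $e_p$ be the weak-$*$ limits in $L^\infty(0,T)$ of $\varepsilon^{-2}H(f_\varepsilon|M)$ and $\frac12\iint|v|^2F_\varepsilon$. By Fatou's lemma, $e_p\ge\frac12\iint|v|^2F$. For a continuous field $\varphi(t,x)$,
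$$
\begin{aligned}
0\le\varepsilon^{-2}H(f_\varepsilon|M_{\varepsilon\varphi})&=\varepsilon^{-2}H(f_\varepsilon|M)-\iint\Big(\frac{w\cdot\varphi}\varepsilon-\frac{|\varphi|^2}2\Big)f_\varepsilon\\
&\rightharpoonup e_g-\tfrac12\|u\|_{L^2}^2+\tfrac12\|u-\varphi\|_{L^2}^2
\end{aligned}\tag{4.8}
$$
weakly in $L^1(0,T)$. Letting $\varphi\to u$ gives $e_g\ge\frac12\|u\|_{L^2}^2$.

Integrate the entropy inequality against a nonnegative function of time. Use (3.1), (3.2), weak lower semicontinuity, and the inequalities of Lemmas 4.1 and 4.3. For a.e. $t$ this gives
$$
e_g(t)+e_p(t)+\int_0^t\Big(\nu\|\nabla u\|_{L^2}^2+\kappa\iint|u-v|^2F\Big)ds\le E_0,\tag{4.9}
$$
which implies (2.1). ∎

## 5. Strong convergence (Theorem 2.2)

### 5.1. Relative entropy bound

The limit density $\rho=\int F\,dv$ is not known to be bounded. As in [7], we use the drag dissipation to absorb the terms in which it appears. Because $\bar F$ has vacuum, we compare the particle distributions through their square roots. Set
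$$
W=u-\bar u,\qquad\sigma=\sqrt F-\sqrt{\bar F},\qquad\mathcal H=\frac12\|W\|_{L^2}^2+\iint(1+|v|^2)\sigma^2\,dvdx .
$$

**Proposition 5.1.** *Under the assumptions of Theorem 2.2, every weak solution with data $(F_0,u_0)$ and energy $\frac12\|u_0\|_{L^2}^2+\frac12\iint|v|^2F_0$ satisfies*
$$
\mathcal H(t)+\frac\kappa2\int_0^t\!\!\int\rho|W|^2\,dxds\le C\int_0^t\mathcal H\,ds\quad\text{for a.e. }t\le T .
$$
*In particular it coincides with $(\bar F,\bar u)$.*

*Proof.* Along the characteristics of $\bar u$, the function $\sqrt{\bar F}$ stays Lipschitz with compact support. Thus $\bar\rho=\int\bar F\,dv$ is bounded. By (2.1), $F|u-v|(1+|v|)$ and $\rho|W|^2$ are integrable, which justifies the quadratic velocity weights below. Put
$$
J=\iint(1+|v|)\,|W|\,|F-\bar F|\,dvdx .
$$

*The fluid.* Subtract the kinetic energy identity of the Vlasov equation from (2.1). Then test the equation for $u$ with $\bar u$, and the equation for $\bar u$ with $W$. We obtain
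$$
\begin{aligned}
\frac12\|W(t)\|_{L^2}^2&+\int_0^t\!\!\int\big(\nu|\nabla W|^2+\kappa\rho|W|^2\big)\\
&\le-\int_0^t\!\!\int W\otimes W:\nabla\bar u+\kappa\int_0^t\!\!\iint W\cdot(v-\bar u)(F-\bar F)\le C\int_0^t(\mathcal H+J)\,ds .
\end{aligned}
$$

*The particles.* Apply Lemma 3.3(c) to $\sqrt{F+\delta}$ and let $\delta\to0$. Combining the result with the equation for $\sqrt{\bar F}$ gives
$$
\partial_t\sigma^2+v\cdot\nabla\sigma^2+\kappa\nabla_v\cdot[(u-v)\sigma^2]=-2\kappa\,\sigma\,W\cdot\nabla_v\sqrt{\bar F},\qquad\sigma(0)=0 .
$$
Multiply by $1+|v|^2$ and integrate. Since $v\cdot(u-v)\le|v|(|\bar u|+|W|)$ and $\sigma^2\le|F-\bar F|$,
$$
\iint(1+|v|^2)\sigma^2(t)\le C\int_0^t(\mathcal H+J)\,ds .
$$

*The coupling term.* From $|F-\bar F|=|\sigma|(\sqrt F+\sqrt{\bar F})$ we get
$$
J\le C\mathcal H^{1/2}\Big(\int(\rho+\bar\rho)|W|^2dx\Big)^{1/2}\le\delta\int\rho|W|^2dx+C_\delta\mathcal H .
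$$
For small $\delta$, the first term is absorbed by the drag dissipation. Gronwall's lemma then gives $\mathcal H=0$. ∎

### 5.2. Proof of Theorem 2.2

By Theorem 2.1 and Proposition 5.1, every subsequence has a further subsequence converging to $(\bar F,\bar u)$. This solution satisfies (2.1) with equality. Comparison with (4.9) yields
$$
e_g=\tfrac12\|\bar u\|_{L^2}^2,\qquad e_p=\tfrac12\iint|v|^2\bar F .
$$
By (4.8) with $\varphi=\bar u$, the time integral of $\varepsilon^{-2}H(f_\varepsilon|M_{\varepsilon\bar u})$ tends to zero. The $L^1$ convergence of $F_\varepsilon$ and the convergence of its time-integrated kinetic energy give the weighted convergence, by Scheffé's lemma. The limit does not depend on the subsequence, so the whole family converges. ∎

## Appendix A. Proof of Lemma 3.2

Since $b\le\varpi\varpi_*$, Lemma 3.1 and the collision symmetries give
$$
\iiint(b+b^2)[\hat\psi]^2MM_*\,d\omega dwdw_*\le C|\psi|_M^2 .
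$$
The bilinear bound in (3.5) follows by Cauchy–Schwarz. The definition of $q_\varepsilon$ can be rewritten as
$$
\varepsilon^{-1}[\gamma]=2q_\varepsilon-\tfrac12(\gamma'\gamma'_*-\gamma\gamma_*).
$$
Inserting this into $\langle\psi\gamma\rangle=\frac14\langle\!\langle[\hat\psi][\gamma]\rangle\!\rangle$ proves the identity in (3.5). The choice $\psi=\gamma-\Pi\gamma$ gives (3.6).

For the first inequality in (3.7), combine $s^2\le1+G$ with Young's inequality,
$$
\tfrac14|w|^2G\le(G\log G-G+1)+e^{|w|^2/4}.
$$
For the second, note that $s^2\log\Lambda\le G\log G-G+1$ when $s>\Lambda$.

If $h\ge1/2$, then (3.8) follows from (3.7) with $L=0$ and from $\tau\le1$. Otherwise let $\lambda=\max(h,\varepsilon^3)$ and $L^2=8\log(1/\lambda)$. By (3.7) and $\tau\le1$, the region $|w|>L$ contributes at most $C_k\lambda$. By (3.6), the region $|w|\le L$ contributes at most
$$
C_k|\Pi s|_M^2+CL^k|s-\Pi s|_M^2\le C_kh+CL^k\big(h^2+\varepsilon^4|q_\varepsilon|_b^2\big).
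$$
Since $L^kh\le L^k\lambda\le C_k$ and $L^2\le24|\log\varepsilon|$, this proves (3.8). ∎

## References

[1] R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, *Arch. Ration. Mech. Anal.* 152 (2000).

[2] R. Alexandre, C. Villani, On the Boltzmann equation for long-range interactions, *Comm. Pure Appl. Math.* 55 (2002).

[3] A. Baradat, L. Ertzbischoff, D. Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.

[4] C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II, *Comm. Pure Appl. Math.* 46 (1993).

[5] E. Bernard, L. Desvillettes, F. Golse, V. Ricci, A derivation of the Vlasov–Navier–Stokes model for aerosol flows from kinetic theory, *Commun. Math. Sci.* 15 (2017).

[6] L. Boudin, L. Desvillettes, C. Grandmont, A. Moussa, Global existence of solutions for the coupled Vlasov and Navier–Stokes equations, *Differential Integral Equations* 22 (2009).

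[7] J. A. Carrillo, Y.-P. Choi, T. K. Karper, On the analysis of a coupled kinetic-fluid model with local alignment forces, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 33 (2016).

[8] C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.

[9] R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989).

[10] R. J. DiPerna, P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, *Arch. Ration. Mech. Anal.* 114 (1991).

[11] R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

[12] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988).

[13] F. Golse, L. Saint-Raymond, The Navier–Stokes limit of the Boltzmann equation for bounded collision kernels, *Invent. Math.* 155 (2004).

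[14] F. Golse, L. Saint-Raymond, The incompressible Navier–Stokes limit of the Boltzmann equation for hard cutoff potentials, *J. Math. Pures Appl.* 91 (2009).

[15] L. Goudenège, C. Olivera, G. Planas, A. Richard, Quantitative approximation of the Vlasov(–Fokker–Planck)–Navier–Stokes system by stochastic particle systems, arXiv:2604.18871.

[16] R. M. Höfer, A. Mecherbet, R. Schubert, Derivation of the monokinetic Vlasov–Stokes equations, arXiv:2511.14612.

[17] S. Li, L. Xiong, A rigorous derivation of the Vlasov–Navier–Stokes model from multicomponent Boltzmann equations, arXiv:2608.27864.

[18] P.-L. Lions, N. Masmoudi, Une approche locale de la limite incompressible, *C. R. Acad. Sci. Paris* 329 (1999).

[19] Y.-L. Luo, J.-X. Nie, Global renormalized solutions to Boltzmann systems modeling mixture gases of monatomic and polyatomic species, arXiv:2601.07480.

[20] B. Perthame, P. E. Souganidis, A limiting case for velocity averaging, *Ann. Sci. École Norm. Sup.* 31 (1998).
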